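\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\bx}{\mathbf x}

\begin{document}
\title[Real roots of random polynomial systems]{Real roots of random polynomial systems: asymptotics in the dimension and in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the real roots of $n$ random polynomials of degree $d$ in $n$ variables with general, possibly discrete, independent coefficients. For fixed $d\ge2$ and $n\to\infty$, a Kac system with centered subgaussian coefficients has $(e^{-(d-1)/2}+o(1))d^{n/2}$ real roots with high probability. We prove a law of this form, with an explicit constant, for a class of weights that also contains the hyperbolic, Weyl, and elliptic ones. The proof rests on a Kac--Rice computation for discrete coefficients that stays accurate in high dimension. For fixed $n$ and $d\to\infty$, we prove variance asymptotics and a central limit theorem for Kostlan--Shub--Smale systems under a $(2+\varepsilon)$-moment condition. This settles a problem recorded by Do and N. Nguyen.
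\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the number of real roots of a square system
\begin{equation}\label{e.sys}
P_\ell(x)=\sum_{|\alpha|\le d}\xi_{\ell\alpha}c_\alpha x^\alpha=0,\qquad \ell=1,\dots,n,\quad x\in\R^n.
\end{equation}
The $\xi_{\ell\alpha}$ are independent real random variables with mean zero and variance one, and the weights $c_\alpha$ are deterministic. Let $N_{n,d}$ be the number of nondegenerate real roots, that is, those at which the Jacobian is invertible. B\'ezout's theorem gives $N_{n,d}\le d^n$.

We first recall the case $n=1$. For equal weights and Gaussian coefficients, Kac \cite{K} found $\E[N_{1,d}]\sim\frac2\pi\log d$, and Erd\H os and Offord \cite{EO} showed that random signs typically give the same number of roots. Maslova \cite{M} obtained the variance and a central limit theorem (CLT). The universality method of Tao and Vu \cite{TV} opened the way to other weights. For weights of polynomial growth, the mean was found in \cite{DNV}, a conditional CLT in \cite{NV}, and the variance asymptotics by Do and N. Nguyen \cite{DN}; see \cite{N26} for irregular weights. Non-Gaussian Weyl polynomials are treated in \cite{ANW,AN}.

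For systems, the best understood model has Gaussian coefficients and the elliptic weights
\begin{equation}\label{e.ell}
c_\alpha^2=\frac{d!}{\alpha!\,(d-|\alpha|)!}.
\end{equation}
Kostlan \cite{Ko} and Shub and Smale \cite{SS} proved that $\E[N_{n,d}]=d^{n/2}$ in this model. Two limits have been studied. As $n\to\infty$, the ratio $N_{n,d}/d^{n/2}$ tends to $1$ in probability. Wschebor \cite{W} proved this for $d\ge3$, and Subag \cite{Su} treated a general class of orthogonally invariant Gaussian systems. For fixed $n\ge 2$ and $d\to\infty$, Armentano, Aza\"is, Dalmao, and Le\'on \cite{AADL} proved that
\begin{equation}\label{e.AADL}
\Var[N_{n,d}]=(V_n+o(1))d^{n/2},\qquad 0<V_n<\infty,
\end{equation}
and they established the CLT in \cite{AADL1}. The non-Gaussian extension of these two results is listed as open in \cite{DN}.

These results use both the Gaussian law and the orthogonal invariance of \eqref{e.ell}. Neither is available for the direct analogue of the Erd\H os--Offord problem, a system whose coefficients are random signs. We solve that problem in high dimension, and we remove the Gaussian hypothesis from \cite{AADL,AADL1}.

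\subsection{Statement of main results}
We start with equal weights.

\begin{theorem}[Real roots of Kac systems]\label{t.kac}
Fix $d\ge2$. Let $c_\alpha=1$, and let the $\xi_{\ell\alpha}$ be independent copies of a subgaussian random variable with mean zero and variance one. Then, as $n\to\infty$,
\[
\frac{N_{n,d}}{d^{n/2}}\longrightarrow e^{-(d-1)/2}\qquad\text{in probability}.
\]
\end{theorem}

For example, almost all systems of $n$ quadratic equations in $n$ unknowns with coefficients $\pm1$ have $(1+o(1))2^{n/2}/\sqrt e$ real solutions. We are not aware of an earlier proof of Theorem~\ref{t.kac}, even for Gaussian coefficients.

Theorem~\ref{t.kac} follows from a quantitative result for product weights. Its hypotheses are as follows.
\begin{itemize}
\item[(A1)] The $\xi_{\ell\alpha}$ are independent, with mean zero and variance one, and $\E\exp(\xi_{\ell\alpha}^2/C_0)\le2$ for a fixed $C_0$.
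\item[(A2)] $c_\alpha=b_{|\alpha|}w_{\alpha_1}\cdots w_{\alpha_n}$, where $b_0,\dots,b_d$ and $w_0,\dots,w_d$ are fixed nonzero reals.
\end{itemize}
Put
\[
\beta:=\Big(\frac{w_0w_2}{w_1^2}\Big)^2,\qquad \theta:=(d-1)\Big(\frac12-\beta\Big).
\]

\begin{theorem}[Real roots in high dimension]\label{t.main}
Fix $d\ge2$ and assume (A1) and (A2). There is $c>0$ such that, for all large $n$, with probability at least $1-n^{-c}$, every real root of \eqref{e.sys} is nondegenerate and
\[
\big|N_{n,d}\,d^{-n/2}-e^{\theta}\big|\le n^{-c}.
\]
If the $\xi_{\ell\alpha}$ also have uniformly bounded densities, then $\E[N_{n,d}]=(e^\theta+O(n^{-c}))d^{n/2}$.
\end{theorem}

\begin{remark}
The elliptic and Weyl weights have $w_j^2=1/j!$, so $\theta=0$. Thus the Shub--Smale count $d^{n/2}$ is universal. The hyperbolic weights $w_j^2=L(L+1)\cdots(L+j-1)/j!$ give $\theta=-(d-1)/(2L)$, and $L=1$ is the Kac case.
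\end{remark}

Our next result concerns large degree.

\begin{theorem}[Variance asymptotics and CLT for elliptic systems]\label{t.var}
Fix $n\ge2$ and take the weights \eqref{e.ell}. Let the $\xi_{\ell\alpha}$ be independent, with mean zero, variance one, and uniformly bounded $(2+\varepsilon)$-moments for some $\varepsilon>0$. Let $\widetilde N_{n,d}$ be the count for Gaussian coefficients. Then, for some $c>0$, as $d\to\infty$,
\[
\Var[N_{n,d}]=\Var[\widetilde N_{n,d}]+O(d^{n/2-c})=(V_n+o(1))d^{n/2},
\]
and
\[
\frac{N_{n,d}-\E[N_{n,d}]}{\sqrt{V_n}\,d^{n/4}}\longrightarrow\mathcal N(0,1)\qquad\text{in distribution}.
\]
\end{theorem}

\begin{remark}
We do not determine the limit law of the fluctuations as $n\to\infty$. For coefficients with atoms, we also do not determine the mean in that limit, because our proof discards an event of probability $e^{-cn}$.
\end{remark}

\subsection{Main ideas of the proof}
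In Theorem~\ref{t.main} there are exponentially many roots, and the errors made in different equations multiply. We therefore need an average relative error of $o(1/n)$ per equation.

We first show that the system has no approximate root at a point with arithmetic structure. This step adapts the decomposition of the sphere due to Rudelson and Vershynin \cite{RV}, which H. Nguyen \cite{HN} applied to condition numbers of polynomial systems. Since $d\ge2$, the structured points have measure at most $n^{-cn}$. This gain lets us replace the root count by a Kac--Rice integral smoothed at a superexponentially small scale. In one variable, smoothed Kac--Rice formulas were combined with Edgeworth expansions in \cite{BCP,DNN,ANW}.

Next, we write the Jacobian determinant as a product of distances and expose one equation at a time. A distance that is the norm of a projection of rank $k$ can be compared with its Gaussian counterpart with relative error roughly $1/(nk)$, apart from a small smoothing error. These errors are summable. Two further estimates are needed: points with large coordinates carry few roots, and typical roots do not form large clusters.

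For Theorem~\ref{t.var}, we approximate the count by a sum of locally dependent variables, in the spirit of \cite{M,NV}. Local counts are bounded by combining stability under perturbation, as in \cite{NS}, with Taylor truncation and B\'ezout's theorem, as in \cite{Y}. Near the coordinate vertices only a few coefficients matter. We control the roots there from a surrounding complex sphere, on which many coefficients matter.

Section~\ref{s.red} contains the reduction to a Kac--Rice integral, and Section~\ref{s.cor} estimates its correlation functions. The theorems are proved in Sections~\ref{s.main} and~\ref{s.var}.

\subsection{Notational conventions}
We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$, and $A\asymp B$ if $A\ll B\ll A$. In Sections~\ref{s.red}--\ref{s.main}, $n$ is large, constants may depend on $d$ and on the data in (A1) and (A2), and $\delta>0$ is a sufficiently small constant. In an exponent $C\delta$, the constant $C$ does not depend on $\delta$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. We write $\sigma$ for the uniform probability measure on the unit sphere $\Sp\subset\R^{n+1}$, and $\chi_k=\sqrt k(1+O(1/k))$ for the mean length of a standard Gaussian vector in $\R^k$.

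\section{Reduction to a Kac--Rice integral}\label{s.red}
\subsection{Normalization}
Homogenize with a variable $x_0$, so that $\alpha=(\alpha_0,\dots,\alpha_n)$ and $|\alpha|=d$. After dividing by a constant and rescaling the variables, we may assume that
\[
c_\alpha=w'_{\alpha_0}w_{\alpha_1}\cdots w_{\alpha_n},\qquad w_0=w_1=w_0'=w_1'=1,\qquad w_2^2=\beta.
\]
The same formula defines $c_\gamma$ for $|\gamma|<d$. Set
\[
\Phi(x)=(c_\alpha x^\alpha)_{|\alpha|=d},\qquad u=\Phi/|\Phi|,\qquad f_\ell=\langle\xi_\ell,u\rangle,\qquad f=(f_1,\dots,f_n),
\]
where $\xi_\ell=(\xi_{\ell\alpha})_\alpha$. For $x\in\Sp$, let $g_x$ be the covariance matrix of the spherical gradient $\nabla f_\ell(x)\in x^\perp$, and put
\[
Z_\ell(x)=g_x^{-1/2}\nabla f_\ell(x),\qquad J(x)=\sqrt{\det(g_x/d)}.
\]
The vector $(f_\ell(x),Z_\ell(x))$ has identity covariance.

The elliptic vector $\Phi^0(x)=(x^\alpha/\sqrt{\alpha!})_\alpha$ satisfies $\langle\Phi^0(x),\Phi^0(y)\rangle=\langle x,y\rangle^d/d!$. The vector $\Phi$ is its image under a bounded diagonal map with bounded inverse. Hence the first two derivatives of $u$ are bounded near $\Sp$, and on $\Sp$ we have
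\begin{equation}\label{e.comp}
|\Phi|\asymp1,\qquad g_x\asymp I,\qquad |u(x)\wedge u(y)|\asymp\min|x\pm y|.
\end{equation}
The $(d+1)$-linear form associated with $\langle P(x),z\rangle$ is uniformly subgaussian at unit vectors. A union bound over a net of size $C^n$ therefore gives, for $t\ge C$,
\begin{equation}\label{e.lip}
\PP\Big(\sup_{1/2\le|x|\le2}\big(\|Df(x)\|+\|D^2f(x)\|\big)>t\sqrt n\Big)\le e^{-ct^2n}.
\end{equation}

\subsection{Arithmetic structure}
With $\xi'$ an independent copy of $\xi$, define
\[
q_{\ell\alpha}(t)=\E\sin^2\big(t(\xi_{\ell\alpha}-\xi'_{\ell\alpha})/2\big),\qquad Q(a)=\min_\ell\sum_\alpha q_{\ell\alpha}(a_\alpha).
\]
The function $\sqrt Q$ is $1$-Lipschitz, and
\begin{equation}\label{e.q}
|\E e^{it\xi_{\ell\alpha}}|\le e^{-q_{\ell\alpha}(t)},\qquad t^2/2-O(t^4)\le q_{\ell\alpha}(t)\le t^2/2.
\end{equation}
We use the parameters
\[
\epsilon=n^{-6\delta n},\qquad T=2/\epsilon,\qquad t_0=n^{d/2-1/10},\qquad h=n^{-\delta/2},\qquad \Lambda=\sqrt n\log n.
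\]
A point $x\in\Sp$ is \emph{flat} if $\|x\|_\infty\le n^{\delta-1/2}$. It is \emph{spread} if its coordinates of modulus at most $n^{\delta-1/2}$ form a vector of norm at least $\kappa$. The constant $\kappa>0$ is chosen in Proposition~\ref{p.red}.

A tuple $\bx=(x^1,\dots,x^j)$, with $j\in\{1,2\}$, is \emph{admissible} if it is one spread point, or a pair of flat points with $\min|x^1\pm x^2|\ge h$. For $t\in\R^j$ write $t\cdot u=\sum_it_iu(x^i)$. When $|t|\le t_0$, the entries of $t\cdot u$ indexed by monomials in the small coordinates are $o(1)$. So \eqref{e.comp} and \eqref{e.q} give $Q(t\cdot u)\ge n^{-2\delta}|t|^2$ for admissible tuples and $|t|\le t_0$.

An admissible tuple is \emph{good} if also $Q(t\cdot u)>n^{3/2}$ for $t_0\le|t|\le T$. A good tuple thus satisfies
\begin{equation}\label{e.good}
Q(t\cdot u)\ge\omega(t)^2\quad\text{for }|t|\le T,\qquad\text{where }\omega(t):=\min(n^{-\delta}|t|,n^{3/4}).
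\end{equation}
Suppose that the inequality in \eqref{e.good} holds for $|t|\le D$, where $D\le T$. Esseen's inequality then gives $\PP(|f_\ell(\bx)|\le s)\ll(n^\delta s)^j$ for all $s\ge1/D$, where $f_\ell(\bx)=(f_\ell(x^i))_i$. The same bound follows for $\E\exp(-|f_\ell(\bx)|^2/s^2)$. By independence,
\begin{equation}\label{e.sb}
\PP\big(|f(\bx)|\le s\sqrt n\big)\le(Cn^\delta s)^{jn},\qquad s\ge1/D.
\end{equation}

\begin{lemma}\label{l.meas}
Let $\mathcal B_j$ be the set of $\bx\in\Sp^j$ with $Q(t\cdot u)\le2n^{3/2}$ for some $t_0\le|t|\le T$. Then $\sigma^{\otimes j}(\mathcal B_j)\le T^2n^{-c_*n}$, where $c_*>0$ depends only on $d$.
\end{lemma}
\begin{proof}
By symmetry assume $|t_1|\ge t_0/2$, and fix $x^2$ if $j=2$. Write $x^1=y/|y|$ with $y$ standard Gaussian. Outside an event of probability $n^{-cn}$ we have $1\le|y|\le\Lambda$. Write $t_1u(x^1)=\tau\Phi(y)$. Round $\tau$ to a multiple of $n^{-d}$, and $t_2$ to an integer. This changes $\sqrt Q$ by $O(1)$, and the rounded $\tau$ satisfies $n^{-1/8}\le|\tau|\ll T$. There are $n^{O(1)}T^2$ choices of $(\tau,t_2,\ell)$. It is therefore enough to show that, for fixed $\ell$, $a$, and $|\tau|\ge n^{-1/8}$,
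\begin{equation}\label{e.fixed}
\PP_y\Big(\sum_\alpha q_{\ell\alpha}(a_\alpha+\tau c_\alpha y^\alpha)\le3n^{3/2}\Big)\le n^{-cn}.
\end{equation}

Split the coordinates into two halves $I_1,I_2$. Outside an event of probability $n^{-cn}$, at least half of the coordinates in $I_1$ have modulus at least $n^{-1/(16d)}$. Condition on such values. There is then a family $\Gamma$ of $\gg n$ squarefree exponents $\gamma$ of degree $d-1$, supported in $I_1$, with $|\tau y^\gamma|\ge n^{-3/16}$.

Take $\gamma\in\Gamma$, $i\in I_2$, and $\alpha=\gamma+e_i$. For $|s|\ge1$ and $\eta>0$,
\[
\PP_{y_i}\big(|\sin(s(a_\alpha+\tau y^\gamma y_i)/2)|\le\eta\big)\ll n^{3/16}\eta.
\]
Also $\PP(|\xi_{\ell\alpha}-\xi'_{\ell\alpha}|\ge1)\gg1$ by the Paley--Zygmund inequality. By Fubini's theorem and Markov's inequality, for each fixed $K$ the term $\alpha$ in \eqref{e.fixed} is at most $Kn^{-1/2}$ with probability $O(n^{-1/16})$.

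Call $i$ deficient if this happens for at least half of the $\gamma\in\Gamma$. These events are independent for different $i$, and each has probability $O(n^{-1/16})$. If $K$ is large, the event in \eqref{e.fixed} forces at least half of $I_2$ to be deficient. This has probability at most $2^n(Cn^{-1/16})^{n/4}$.
\end{proof}

Let $\mathcal U=[-n^\delta\epsilon,n^\delta\epsilon]^n$. Preimages under $f$ are taken in $\Sp$.

\begin{proposition}\label{p.red}
\textup{(a)} There is an event $\mathcal E$ of probability at least $1-n^{-cn}$ on which the supremum in \eqref{e.lip} is at most $\Lambda$ and every admissible tuple with $|f(\bx)|\le2n^{1/2+\delta}\epsilon$ is good.

\textup{(b)} If $\kappa$ is small enough, then with probability at least $1-e^{-cn}$, every $\zeta\in\mathcal U$ is a regular value of $f$ with exactly $2N_{n,d}$ preimages, all of them good. For uniformly bounded densities, the probability can be made at least $1-d^{-n}$.
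\end{proposition}
\begin{proof}
(a) For an admissible tuple that is not good, let $D(\bx)$ be the least value of $|t|\ge t_0$ with $Q(t\cdot u)\le n^{3/2}$. For dyadic $D\le T$, take a maximal $1/D$-separated subset of $\{\bx:D\le D(\bx)<2D\}$. The balls of radius $1/(2D)$ about its points are disjoint and lie in $\mathcal B_j$. Hence it has at most $(CD)^{jn}T^2n^{-c_*n}$ points.

Assume the derivative bound. If $|f|\le2n^{1/2+\delta}\epsilon$ at a tuple of this class, then $|f|\ll n^{1/2+\delta}/D$ at a point of the net. By \eqref{e.sb}, this has probability at most $C^nn^{16\delta n-c_*n}$. Sum over the $O(n\log n)$ values of $D$, and use \eqref{e.lip}.

(b) A point that is not spread lies within $\kappa$ of a vector with at most $n^{1-2\delta}$ nonzero coordinates. Such points are covered by $e^{o(n)}$ balls of radius $4\kappa$ centered on $\Sp$. At a fixed point, each $f_\ell$ has variance one and a bounded fourth moment, so $\PP(|f|\le c_1\sqrt n)\le e^{-c_1n}$ for some $c_1>0$. Apply \eqref{e.lip} with a constant $t$, and choose $\kappa$ small in terms of $c_1/t$. With probability $1-e^{-cn}$ we then have $|f|\gg\sqrt n$ at all points that are not spread.

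If the densities are bounded, then $f_\ell(x)$ has a bounded density \cite{RV15}, so $\PP(|f|\le s\sqrt n)\le(Cs)^n$ for every $s$. Taking $t$ large and then $\kappa$ small reduces the failure probability to $d^{-2n}$.

On the intersection of this event with $\mathcal E$, every point with $|f|\le2n^{1/2+\delta}\epsilon$ belongs to
\[
Y=\{x\text{ good}:|f(x)|\le2n^{1/2+\delta}\epsilon\}.
\]
By \eqref{e.sb}, $\PP(x\in Y)\le(Cn^{2\delta}\epsilon)^n$ for every $x$. Suppose that $f(x)\in\mathcal U$ and $Df(x)v=0$ for a unit tangent vector $v$. By Taylor's formula, $Y$ contains the $\epsilon$-neighborhood of the arc of length $\sqrt\epsilon$ from $x$ in direction $v$. Thus $\sigma(Y)\ge\epsilon^{-1/2}(c\epsilon)^n$. By Markov's inequality, this has probability at most $\sqrt\epsilon(Cn^{2\delta})^n\le n^{-cn}$.

Similarly, a zero with $x_0=0$ puts an $\epsilon$-ball inside $Y\cap\{|x_0|\le\epsilon\}$. This has probability at most $\epsilon(Cn^{2\delta})^n$. Off these events, the number of preimages is locally constant on the connected set $\mathcal U$, and equals $2N_{n,d}$ at $\zeta=0$.
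\end{proof}

\subsection{The Kac--Rice integral}
Fix an even Schwartz function $\varphi\ge0$ of integral one whose Fourier transform $\widehat\varphi(t)=\int\varphi(s)e^{-ist}ds$ is supported in $[-1,1]$. Put $\varphi_\epsilon(s)=\sqrt{2\pi}\,\epsilon^{-1}\varphi(s/\epsilon)$ and
\[
W(x)=\frac{|\det(Z_1(x),\dots,Z_n(x))|}{\chi_1\cdots\chi_n}\prod_{\ell=1}^n\varphi_\epsilon(f_\ell(x)).
\]
Let $\nu$ be the probability measure on $\R^n$ with density $\prod_\ell\epsilon^{-1}\varphi(\zeta_\ell/\epsilon)$. Then $\nu(\mathcal U^c)$ is negligible. The area of $\Sp$ is $2(2\pi)^{n/2}/(\chi_1\cdots\chi_n)$. So for every Borel set $A\subset\Sp$, possibly random, the area formula reads
\begin{equation}\label{e.area}
d^{n/2}\int_AJW\,d\sigma=\frac12\int\#\big(f^{-1}(\zeta)\cap A\big)\,d\nu(\zeta).
\end{equation}

\section{Estimates for the correlation functions}\label{s.cor}
Define $\rho^{(1)}(x)=\E[W(x)]$ and $\rho^{(2)}(x,y)=\E[W(x)W(y)]$. We estimate them by successive conditioning, using
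\begin{equation}\label{e.height}
|\det(Z_1,\dots,Z_n)|=\prod_{\ell=1}^n|\Pi^{(\ell)}Z_\ell|.
\end{equation}
Here $\Pi^{(\ell)}$ is the orthogonal projection onto $\{Z_1,\dots,Z_{\ell-1}\}^\perp$. It is determined by the earlier equations, and it has rank $n-\ell+1$ unless an earlier factor vanishes. It thus suffices to treat one equation, uniformly over deterministic projections.

For that equation, write $\xi=\xi_\ell$, $Z=Z_\ell$, and
\begin{equation}\label{e.four}
\Psi:=\prod_{i=1}^j\varphi_\epsilon(f_\ell(x^i))=(2\pi)^{-j/2}\int_{|t|\le T}\prod_{i}\widehat\varphi(\epsilon t_i)\,e^{\mathrm i\langle t\cdot u,\xi\rangle}\,dt.
\end{equation}
We call a frequency $t$ \emph{low} if $|t|\le n^{2\delta}$, and \emph{high} otherwise.

\subsection{A general upper bound}
\begin{lemma}\label{l.crude}
Let $\bx$ be good.

\textup{(a)} If $p\ge0$ is a polynomial in $\xi$ of bounded degree with coefficients of size $n^{O(1)}$, then $\E[\Psi p]\le n^{5\delta}\E[p]$ up to a negligible term. This remains true if $\varphi(s)$ is replaced by $s^{2m}\varphi(s)$ for a fixed $m$.

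\textup{(b)} Let $\Pi$ have rank $k\ge\sqrt n$, and let $B$ be the event $\big||\Pi Z(x^i)|^2/k-1\big|>k^{-1/3}$. Then $\E[\Psi 1_B(1+\sum_{i'}|Z(x^{i'})|^2)]$ is negligible.

\textup{(c)} Let $\mathcal A$ be a set of exponents on which all $|u_\alpha(x^i)|\ll n^{-1/4}$. Let $\Delta$ be the Gram determinant of the vectors $(u_\alpha(x^i))_{\alpha\in\mathcal A}$. Then
\[
\rho^{(j)}(\bx)\le\Delta^{-n/2}\exp(O(n^{2/3})).
\]
\end{lemma}
\begin{proof}
(a) The low frequencies in \eqref{e.four} contribute $O(n^{4\delta}\E[p])$. For the high ones, expand $p$ into $n^{O(1)}$ monomials. Each involves $O(1)$ variables, so its expectation against $e^{\mathrm i\langle a,\xi\rangle}$ is $O(e^{-Q(a)})$. Now use \eqref{e.good} and $\log T\ll n\log n$. The modified kernel also has a bounded Fourier transform supported in $[-1,1]$.

(b) Let $X=|\Pi Z(x^i)|^2/k-1$. The Hanson--Wright inequality \cite{RV13} gives $\E[X^{2m}]\ll_mk^{-m}$. Use $1_B\le k^{2m/3}X^{2m}$ in (a), with $m$ large.

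(c) At low frequencies, \eqref{e.q} gives $Q(t\cdot u)\ge\frac12(1-n^{-1/3})\sum_{\alpha\in\mathcal A}(t\cdot u)_\alpha^2$. Since $\Delta\le1$, it follows that $\E[\Psi]\le\Delta^{-1/2}(1+O(n^{-1/3}))$. By (b), for projections of rank $k\ge\sqrt n$,
\[
\E\Big[\Psi\prod_i|\Pi_iZ(x^i)|\Big]\le\Delta^{-1/2}\chi_k^j\,(1+O(k^{-1/3})).
\]
For smaller ranks the left side is at most $n^2$, by (a). Multiply these bounds using \eqref{e.height}.
\end{proof}

\subsection{Comparison with the Gaussian case}
Let $x,y\in\Sp$ have all coordinates bounded by $\mu$, and put $r=\langle x,y\rangle$. The squarefree entries of $\Phi$ and $\Phi^0$ agree. The remaining entries form vectors of norm $O(\mu)$, and so do their derivatives in a unit direction $v$, since $\sum x_i^4+\sum x_i^2v_i^2\le2\mu^2$. Hence, for unit vectors $v\perp x$ and $v'\perp y$,
\begin{equation}\label{e.cov}
\begin{aligned}
\varrho:=\langle u(x),u(y)\rangle&=r^d+O(\mu^2),\\
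\langle\partial_vu(x),u(y)\rangle&=dr^{d-1}\langle v,y\rangle+O(\mu^2),\\
\langle\partial_vu(x),\partial_{v'}u(y)\rangle&=dr^{d-1}\langle v,v'\rangle+d(d-1)r^{d-2}\langle v,y\rangle\langle v',x\rangle+O(\mu^2).
\end{aligned}
\end{equation}
In particular, $\|g_x/d-I\|\ll\mu^2$. Write $\widetilde\E$ for expectation with standard Gaussian coefficients.

\begin{lemma}\label{l.llt}
Let $\bx$ be good, with $\mu:=\max_i\|x^i\|_\infty\le n^{-1/8}$. If $j=2$, assume also $|\langle x^1,x^2\rangle|\le n^{-1/8}$. Let $\Pi_i$ have rank $k_i\ge k\ge1$, and put $z_i=\Pi_iZ(x^i)/\sqrt{k_i}$. Then
\[
\Big|\E\Big[\Psi\prod_i|z_i|\Big]-\widetilde\E\Big[\Psi\prod_i|z_i|\Big]\Big|\ll\eta_k:=n^{C\delta}\Big(\mu^4+\frac{\mu^2}k\Big)+n^{-\delta/2}2^{-k/4}.
\]
\end{lemma}
\begin{proof}
Let $S=n^{\delta/2}$ and $e_s(z)=\exp(-s^2|z|^2/2)$. We smooth the norm by setting
\[
H(z)=\sqrt{2/\pi}\int_0^\infty\big(1-1_{s\le S}\,e_s(z)\big)\frac{ds}{s^2}.
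\]
Without the indicator this expression equals $|z|$. Hence
\begin{equation}\label{e.H}
0\le H(z)-|z|\le e_S(z)/S.
\end{equation}
The derivatives of $H$ and $e_S$ of orders $1$ to $6$ are $O(S^6)$, uniformly in the dimension. Let $F=\prod_iF_i(z_i)$ with each $F_i\in\{H,e_S\}$. We claim that
\begin{equation}\label{e.smooth}
|\E[\Psi F]-\widetilde\E[\Psi F]|\ll n^{C\delta}(\mu^4+\mu^2/k).
\end{equation}

\emph{High frequencies.} The variable $e_s(z_i)$ is the average of $e^{\mathrm i\langle a,\xi\rangle}$ over a Gaussian vector $a$. The length of $a$ is $s/\sqrt{k_i}$ times that of a standard Gaussian vector in $\R^{k_i}$. If $s\le S$ and $t$ is high, then $|a|\le\omega(t)/4$ except with probability at most $\lambda(t):=\exp(-c\,\omega(t)^2/S^2)$. By \eqref{e.good} and the Lipschitz property of $\sqrt Q$,
\[
\Big|\E\Big[e^{\mathrm i\langle t\cdot u,\xi\rangle}\prod_ie_{s_i}(z_i)\Big]\Big|\ll\lambda(t),\qquad0\le s_i\le S.
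\]
Insert the integral for each factor $H$ in $\E[e^{\mathrm i\langle t\cdot u,\xi\rangle}F]$. The expectation inside the integrals is $O(\lambda(t))$. It is also $O(\prod\min(1,s_i^2))$, with the product over the variables of integration. Interpolating with exponents $1/4$ and $3/4$ gives
\[
|\E[e^{\mathrm i\langle t\cdot u,\xi\rangle}F]|\ll\lambda(t)^{1/4}.
\]
The integral of this bound over the high frequencies is negligible. The same holds for $\widetilde\E$, since $Q(a)\le|a|^2/2$.

\emph{Low frequencies.} Their contribution is $\E[G(X)]$, where
\[
X=(f_\ell(x^i),z_i)_i=\sum_\alpha\xi_\alpha v_\alpha,\qquad\sum_\alpha|v_\alpha|^2\le4,\qquad\max_\alpha|v_\alpha|^2\ll\mu^4+\mu^2/k.
\]
The last bound uses $|u_\alpha|\ll\mu^2$ and $|\nabla u_\alpha|\ll\mu$, which hold because $d\ge2$. The function $G$ is even, and its derivatives up to order six are $O(n^{C\delta}(1+|X|)^2)$.

Replace the $\xi_\alpha$ by Gaussians one at a time, and expand to fourth order. The remainders sum to $O(n^{C\delta}\sum|v_\alpha|^4)$. The third-order term at step $\alpha$ is a bounded multiple of the expectation of $\partial_{v_\alpha}^3G$ at a hybrid sum. This function is odd, so its expectation at a centered Gaussian vector vanishes. A second replacement, to third order, bounds the term by $O(n^{C\delta}|v_\alpha|^3\sum_\gamma|v_\gamma|^3)$. Both $\sum|v_\alpha|^4$ and $(\sum|v_\alpha|^3)^2$ are $O(\max|v_\alpha|^2)$, so \eqref{e.smooth} follows.

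\emph{Removing the smoothing.} By \eqref{e.H},
\[
0\le\prod_iH(z_i)-\prod_i|z_i|\le S^{-1}\sum_ie_S(z_i)\prod_{i'\ne i}H(z_{i'}).
\]
By \eqref{e.smooth}, it suffices to bound the Gaussian expectation of $\Psi$ times the right side. Given the values $f_\ell(x^i)$, the covariance of $Z(x^i)$ is at least $I/2$, by \eqref{e.cov}. The conditional mean of $e_S(z_i)^2$ is therefore at most
\[
(1+S^2/k_i)^{-k_i/2}\le2^{-k/2}+e^{-S^2/4}.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Since $\mu^2\ge1/(n+1)$, the errors satisfy
\begin{equation}\label{e.sum}
\sum_{k\le n}\eta_k\ll n^{1+C\delta}\mu^4+n^{-\delta/2}.
\end{equation}

\subsection{Asymptotics of the one-point correlation function}
\begin{lemma}\label{l.one}
If $x$ is good and $\mu=\|x\|_\infty\le n^{-1/8}$, then
\[
\log\rho^{(1)}(x)=O\big(n^{1+C\delta}\mu^4+n^{-\delta/2}\big),\qquad\log J(x)=\theta\,(n\|x\|_4^4-2)+O(n\mu^4).
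\]
\end{lemma}
\begin{proof}
In the Gaussian case $f_\ell(x)$ and $Z(x)$ are independent. So Lemma~\ref{l.llt} gives, for $\Pi$ of rank $k$,
\begin{equation}\label{e.row}
\E[\Psi|\Pi Z|]=\chi_k(1+O(\eta_k)).
\end{equation}
The first claim follows from \eqref{e.height} and \eqref{e.sum}.

For the second, let $E_m=\sum_{|\gamma|=m}c_\gamma^2x^{2\gamma}$. The generating function $\sum E_mz^m$ is, up to degree $d$, a product over the coordinates. Its logarithm is $z+(\beta-\frac12)\|x\|_4^4z^2$, with an error $O(\mu^4)$ in each coefficient. Thus
\[
m!\,E_m=1+m(m-1)(\beta-\tfrac12)\|x\|_4^4+O(\mu^4),\qquad\frac{E_{d-1}}{E_d}=d\big(1+2\theta\|x\|_4^4+O(\mu^4)\big).
\]
Next,
\begin{equation}\label{e.grad}
\sum_{i=0}^n|\partial_i\Phi|^2=\sum_{|\gamma|=d-1}x^{2\gamma}\sum_{i=0}^n(\gamma_i+1)^2c_{\gamma+e_i}^2.
\end{equation}
The inner sum is always $nc_\gamma^2+O(1)$. It equals $n+1+(4\beta-1)(d-1)=n+d-4\theta$ if $\gamma$ is squarefree and $\gamma_0=0$. The sum of $x^{2\gamma}$ over the other $\gamma$ is $O(\mu^2)$. By Euler's identity and \eqref{e.cov},
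\[
\tr g_x=\frac{\sum_i|\partial_i\Phi|^2}{E_d}-d^2-\big|\nabla\log|\Phi|\big|^2=d\big(n-4\theta+2\theta n\|x\|_4^4\big)+O(n\mu^4).
\]
Finally, $2\log J=\tr(g_x/d-I)+O(n\mu^4)$.
\end{proof}

Let $\mathcal G$ be the set of good points. Let $\mathcal G'$ be the set of good flat points with $|n\|x\|_4^4-3|\le n^{-1/4}$. Under $\sigma$, the quantity $n\|x\|_4^4$ has mean $3+O(1/n)$ and variance $O(1/n)$. Also $\sigma(\|x\|_\infty>t)\le2(n+1)e^{-nt^2/2}$. With Lemma~\ref{l.meas}, these facts give $\sigma(\mathcal G')=1-O(n^{-1/2})$.

\begin{lemma}\label{l.first}
We have $\int_{\mathcal G'}J\rho^{(1)}d\sigma=e^\theta+O(n^{-c})$ and $\int_{\mathcal G\setminus\mathcal G'}J\rho^{(1)}d\sigma=O(n^{-c})$.
\end{lemma}
\begin{proof}
The first assertion follows from Lemma~\ref{l.one}. For the second, we distinguish two regions according to $\mu=\|x\|_\infty$.

\emph{The region $\mu\le n^{-1/8}$.} Lemma~\ref{l.one} gives $J\rho^{(1)}\ll\exp(Cn\|x\|_4^4+Cn^{1+C\delta}\mu^4)$. The second term in the exponent is $o(1)$ at flat points and $o(n\mu^2)$ throughout. Its exponential therefore has bounded moments on this region.

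The same is true for the first term. Indeed, $\|x\|_4\le n^{-1/16}$ here, and concentration on the sphere gives $\sigma(\|x\|_4>2n^{-1/4}+t)\le e^{-cnt^2}$. So $J\rho^{(1)}$ is bounded in $L^2$ on the good points of this region. By the Cauchy--Schwarz inequality, those outside $\mathcal G'$ contribute $O(n^{-1/4})$.

\emph{The region $\mu>n^{-1/8}$.} Let $I=\{i:|x_i|>n^{-1/4}\}$ and $s=\sum_{i\notin I}x_i^2$. Then $1\le|I|\le\sqrt n$ and $\kappa^2\le s\le1-n^{-1/4}$. Let $A_m$ and $B_m$ be the parts of $E_m$ coming from exponents supported in $I$ and in $I^c$, respectively. We have $A_1=1-s$ and $B_m=s^m/m!+O(n^{-1/2})$.

Apply Lemma~\ref{l.crude}(c) to the exponents not supported in $I$. For this choice,
\[
\Delta|\Phi|^2=\sum_{m=1}^dA_{d-m}B_m\asymp1.
\]
On the other hand, \eqref{e.grad} gives $|\Phi|^2\tr g_x\le nE_{d-1}+O(1)$. Hence
\[
\frac sn|\Phi|^2\tr g_x\le\sum_{m=1}^dmA_{d-m}B_m+O(n^{-1/2})\le d\Delta|\Phi|^2-A_1B_{d-1}+O(n^{-1/2}).
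\]
Since $A_1B_{d-1}\gg n^{-1/4}$, the arithmetic--geometric mean inequality yields
\[
J\rho^{(1)}\le\Big(\frac{\tr g_x}{nd\Delta}\Big)^{n/2}e^{O(n^{2/3})}\le s^{-n/2}e^{-cn^{3/4}}.
\]

For a fixed set $I$ of size $k$, the variable $s$ has a beta distribution under $\sigma$, with density at most $n^ks^{(n-1-k)/2}(1-s)^{k/2-1}$. The integral of $s^{-n/2}$ over $s\ge\kappa^2$ is thus $\exp(O(\sqrt n\log n))$. The number of sets $I$ obeys the same bound, so this region contributes a negligible amount.
\end{proof}

\subsection{The two-point correlation function}
\begin{lemma}\label{l.two}
The integral of $\rho^{(2)}$ over all good pairs, with respect to $\sigma\otimes\sigma$, is at most $1+O(n^{-c})$.
\end{lemma}
\begin{proof}
The overlap $r=\langle x,y\rangle$ has density $O(\sqrt n\,(1-r^2)^{(n-2)/2})$. For a good pair, $1-r^2\gg n^{-\delta}$. So \eqref{e.cov} gives $1-\varrho^2\ge(1-r^4)(1-n^{-1/2})$. By Lemma~\ref{l.crude}(c), with all exponents, the pairs with $|r|>n^{-1/8}$ contribute at most
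\[
e^{O(n^{2/3})}\max_{|r|\ge n^{-1/8}}(1+r^2)^{-n/2},
\]
which is negligible. It remains to prove that
\begin{equation}\label{e.two}
\rho^{(2)}(x,y)\le(1+O(n^{-c}))(1-\varrho^2)^{-n/2}\qquad\text{if }|r|\le n^{-1/8}.
\end{equation}
Indeed, the right side is at most $(1+O(n^{-c}))e^{Cnr^4}$, whose integral over this range is $1+O(n^{-c})$.

Consider one Gaussian equation and projections $\Pi_1,\Pi_2$ of positive ranks $k_1,k_2\in\{k-1,k\}$. Let $(U_1,U_2)$ have the law of $(\Pi_1Z(x),\Pi_2Z(y))$ given $f_\ell(x)=f_\ell(y)=0$. Conditioning decreases covariance, so $\E|U_i|\le\chi_{k_i}$.

Let $e\in x^\perp$ be the unit vector along $y-rx$. By \eqref{e.cov}, the cross-covariance $\Sigma$ of $U_1,U_2$ is the sum of a matrix of norm $O(n^{-1/8})$ and a matrix of rank one and norm $O(|\Pi_1e|)$. We bound $\Cov(|U_1|,|U_2|)$ in two ways. Gaussian interpolation bounds it by $\|\Sigma\|$, because the norm is $1$-Lipschitz. Alternatively, write
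\[
|U_i|=\sqrt{k_i}+\frac{|U_i|^2-k_i}{2\sqrt{k_i}}+R_i,\qquad\E[R_i^2]\ll1/k.
\]
Since $\Cov(|U_1|^2,|U_2|^2)=2\|\Sigma\|_{\rm HS}^2\ll kn^{-1/4}+1$, this gives the bound $O(n^{-1/4}+k^{-1/2})$. By Lemma~\ref{l.llt}, we obtain for general coefficients
\begin{equation}\label{e.row2}
\frac{\E[\Psi|\Pi_1Z(x)||\Pi_2Z(y)|]}{\chi_{k_1}\chi_{k_2}(1-\varrho^2)^{-1/2}}\le1+O\Big(\eta_k+\frac{n^{-1/8}}k+\min\Big(\frac{|\Pi_1e|}k,k^{-3/2}\Big)\Big).
\end{equation}

Let $m=\lfloor\sqrt n\rfloor$, and let $\Pi$ be the projection at $x$ after the first $n-m$ equations. For these equations $k>m$, so the errors in \eqref{e.row2} sum to $O(n^{-c})$. For the last $m$ equations $|\Pi_1e|\le|\Pi e|$, so the minima sum to $O(\min(|\Pi e|\log n,1))$. The product of the right sides for these equations is therefore at most
\[
(1+O(n^{-c}))(1+C|\Pi e|\log n).
\]

The term $1$ in the last factor gives the right side of \eqref{e.two}. For the other term, note that $|\Pi e|$ times the volume spanned by $Z_1(x),\dots,Z_{n-m}(x)$ is the volume spanned by $e$ and these vectors. Expand this volume as in \eqref{e.height}, with $e$ first. Every rank at $x$ drops by one, so \eqref{e.row2} gains a factor $\chi_m/\chi_n\ll n^{-1/4}$. This proves \eqref{e.two}.
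\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}
Lemma~\ref{l.two} omits pairs of nearby points. To handle them, we discard points where the Jacobian is atypically singular. Let $m=\lceil hn\rceil$. Call $x$ \emph{regular} if, for every $\ell$:
\begin{itemize}
\item[(R1)] $|f_\ell(x)|\le n^\delta\epsilon$;
\item[(R2)] $Z_\ell(x)$ has distance at least $n^{-3}$ from the span of the other $Z_i(x)$;
\item[(R3)] if $\ell>m$, then $Z_\ell(x)$ has distance at least $\sqrt m/2$ from the span of $\{Z_i(x):i>m,\ i\ne\ell\}$.
\end{itemize}
Let $\mathcal R$ be the random set of regular points, and put
\[
M=\int_{\mathcal G}JW\,d\sigma,\qquad M'=\int_{\mathcal G'\cap\mathcal R}JW\,d\sigma.
\]

\begin{lemma}\label{l.reg}
Both $\E[M]$ and $\E[M']$ equal $e^\theta+O(n^{-c})$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l.first}, it suffices to show that $\E[W(x)1_{x\notin\mathcal R}]\ll1/n$ for $x\in\mathcal G'$. Fix $\ell$ and expose equation $\ell$ last. Its factor is $\Psi|\langle v,Z_\ell\rangle|/\chi_1$, for a unit vector $v$ determined by the other equations.

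The conditional expectation of this factor, on the event that a condition fails for $\ell$, is $O(n^{-2})$. For (R1), use Lemma~\ref{l.crude}(a) with the modified kernel and a high power. For (R2), use $\E[\Psi]\ll n^{5\delta}$. For (R3), use Lemma~\ref{l.crude}(b) with rank $m+1$. The other factors have total expectation $O(1)$, by \eqref{e.row}. Now sum over $\ell$.
\end{proof}

\begin{lemma}\label{l.cluster}
On $\mathcal E$, if $x\in\mathcal R$ and $\zeta\in\R^n$, then at most $e^{o(n)}$ points of $f^{-1}(\zeta)\cap\mathcal R$ lie within distance $h$ of $\pm x$.
\end{lemma}
\begin{proof}
By symmetry, consider the points near $x$. For a matrix with independent rows, the sum of the inverse squares of the singular values equals the sum of the inverse squares of the distances from each row to the span of the others. By (R2) and \eqref{e.comp}, the least singular value of $Df$ at a regular point is therefore $\gg n^{-7/2}$. Taylor's formula shows that the points of $f^{-1}(\zeta)\cap\mathcal R$ are $n^{-5}$-separated.

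Apply the same identity to the rows $Z_\ell(x)$, $\ell>m$. By (R3), the sum is at most $4/h$. Hence $Df(x)$ has at most $m+O(s^2/h)$ singular values below $s$. Take $s=K\Lambda h$, with $K$ a large constant. Let $V\subset x^\perp$ be the span of the corresponding right singular vectors. Then $\dim V\ll hn\log^2n$.

Write the points under consideration as $(x+v)/|x+v|$, with $v\perp x$ and $|v|\le2h$. Two of them satisfy $f(x+v)=f(x+v')$, so
\[
|Df(x)(v-v')|\ll\Lambda h|v-v'|.
\]
For large $K$, the distance from $v-v'$ to $V$ is thus at most $|v-v'|/2$. The projections onto $V$ are then $n^{-5}/4$-separated points in its unit ball. Their number is at most $n^{6\dim V}=e^{o(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
A noncritical point of $f^{-1}(\zeta)$ gives a nondegenerate solution $(x,t)$ of
\[
P(x)=t\zeta,\qquad t^2=|\Phi(x)|^2,\qquad|x|^2=1.
\]
So B\'ezout's theorem and \eqref{e.area} give $M'\ll d^{n/2}$ always. Hence $\E[(M')^21_{\mathcal E^c}]$ is negligible.

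On $\mathcal E$, write $(M')^2$ as a double integral. By \eqref{e.area} and Lemma~\ref{l.cluster}, the pairs with $\min|x\pm y|<h$ contribute at most $e^{o(n)}d^{-n/2}M'$. The other pairs are admissible, and they are good by (R1) and Proposition~\ref{p.red}(a). Since $J=e^\theta+O(n^{-c})$ on $\mathcal G'$, Lemma~\ref{l.two} gives
\[
\E[(M')^2]\le e^{2\theta}+O(n^{-c}).
\]
With Lemma~\ref{l.reg}, this shows that $\Var[M']+\E|M-M'|\ll n^{-c}$.

On the event in Proposition~\ref{p.red}(b), all real roots are nondegenerate, and \eqref{e.area} gives
\[
M'\le N_{n,d}\,d^{-n/2}\le M/\nu(\mathcal U).
\]
Chebyshev's and Markov's inequalities prove the first assertion, after decreasing $c$. For bounded densities, the complementary event has probability at most $d^{-n}$. Both $M'$ and $N_{n,d}d^{-n/2}$ are always $O(d^{n/2})$, so taking expectations proves the second assertion.
\end{proof}

\section{Proof of Theorem \ref{t.var}}\label{s.var}
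Now $n$ is fixed and $d$ is large. Constants may depend on $n$ and on the moment bound, and we take $\varepsilon\le1$. An event is \emph{overwhelming} if its probability is $1-O(d^{-A})$ for every $A$. Set
\[
R=\log^{10}d,\qquad\eta=\exp(-\log^2d).
\]
In homogeneous form, $P_\ell=\langle\xi_\ell,\Phi\rangle$ with $\Phi_\alpha(x)=\binom d\alpha^{1/2}x^\alpha$. For a unit vector $x\in\mathbb C^{n+1}$, the numbers $|\Phi_\alpha(x)|^2$ are multinomial probabilities. Relative entropy dominates squared Hellinger distance, so
\begin{equation}\label{e.multi}
|\Phi_\alpha(x)|^2\le\exp\Big(-\sum_i\big(\sqrt{\alpha_i}-\sqrt d\,|x_i|\big)^2\Big).
\end{equation}
Call $x$ \emph{remote} if two of its coordinates have modulus at least $cR/\sqrt d$, for a small fixed $c>0$.

\subsection{Small ball estimates}
\begin{lemma}\label{l.ball}
Let $x$ be a remote unit vector. If $x$ is real, the full gradient $\nabla P_\ell(x)\in\R^{n+1}$ lies in any given $\eta$-ball with probability at most $d^C\eta^{n+1}$. If $x$ is proportional to $(1,z)$, with $z\in\mathbb C^n$ and $|z|\le1$, then $P_\ell(x)$ lies in any given $\eta$-disc with probability at most $d^C\eta\min(1,\eta/|\im z|)$.
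\end{lemma}
\begin{proof}
In the two cases let $a=\partial_v\Phi(x)$ and $a=\re(\zeta\Phi(x))$, where $|v|,|\zeta|\le1/\eta$. We claim that
\begin{equation}\label{e.char}
\|a\|_\infty\ge1\quad\Longrightarrow\quad|\E e^{\mathrm i\langle a,\xi_\ell\rangle}|\le\exp(-c\log^4d).
\end{equation}
Choose $c_1\in(0,1)$ such that $|\E e^{\mathrm it\xi_{\ell\alpha}}|\le e^{-t^2/4}$ for $|t|\le c_1$. Label the two largest coordinates $x_0,x_1$. Among the $\alpha$ with $|a_\alpha|>c_1$, choose one with $\alpha_1$ maximal. By \eqref{e.multi}, in degrees $d$ and $d-1$, we have $\alpha_i=d|x_i|^2(1+O(\log^{-9}d))$ for $i=0,1$.

Let $m=\lfloor\log^4d\rfloor$ and $\alpha(k)=\alpha+k(e_1-e_0)$ for $0\le k\le2m$. The numbers $p_k=\binom d{\alpha(k)}^{1/2}|x_1/x_0|^k$ have successive ratios $1+O(\log^{-9}d)$, so $p_k\asymp p_0$. Moreover, $a_{\alpha(k)}=p_ks_k$, where $s_k$ has the form $(\pm1)^k(A+Bk)$ or $\re(Ae^{\mathrm ik\vartheta})$. In either case $|s_0|\le2|s_k|+|s_{2k}|$. Thus $\sum_{k=1}^{2m}a_{\alpha(k)}^2\gg m$. All these entries have modulus at most $c_1$, by maximality. This proves \eqref{e.char}.

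At the remaining frequencies, $|a|\le d^C$. In the real case $|a|\ge|v|$. In the complex case, the quadratic form $\zeta\mapsto|a|^2$ has eigenvalues $\frac12(1\pm|\sum x_i^2|^d)$. The smaller one is $\gg|\im z|^2$, because $1-|\sum x_i^2|^2=4|\re x\wedge\im x|^2$. Esseen's inequality now gives both estimates.
\end{proof}

\subsection{Reduction to locally dependent counts}
Cover $\R\PP^n$ by the cubes $\{x_i=1,\ |x_k|\le1\}$, $0\le i\le n$. Divide them into cubical cells of side $1/\lceil\sqrt d\rceil$. Keep the $O(d^{n/2})$ cells at distance at least $R/(2\sqrt d)$ from the center $e_i$ of their cube. Their points, once normalized, are remote.

For a kept cell $K$ with center $x_K$, define
\[
F^K(z)=\frac{P(x)}{\langle x,x_K/|x_K|\rangle^d},\qquad x=x_K+z/\sqrt d,
\]
where $z\in\mathbb C^n$ is the chart variable and the pairing is bilinear. The cell lies in $\|z\|_\infty\le1/2$. On the closed unit polydisc, $F^K$ is holomorphic and the modulus of the denominator is comparable to $|x|^d$.

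Call $K$ \emph{$s$-stable} if $|F^K|+s_{\min}(DF^K)\ge s$ on $K$ and $|F^K|\ge s$ on $\partial K$. Here $s_{\min}$ is the least singular value. A perturbation of $C^1$ norm below $s/4$ then preserves the number $N_K$ of roots in $K$: along the linear homotopy, roots stay nondegenerate and avoid $\partial K$.

\begin{lemma}\label{l.stable}
With overwhelming probability, all kept cells are $\eta^2$-stable, and the discarded cells contain $O(R^{2n})$ roots in total.
\end{lemma}
\begin{proof}
By Markov's inequality, the coefficient array has Euclidean norm at most $\exp(\log^{3/2}d)$ with overwhelming probability. Assume this. The first two derivatives of $P$ on the unit ball are then at most $\eta^{-o(1)}$.

Suppose that $|P|+s_{\min}(DP|_{x^\perp})<\eta$ at a unit vector over a kept cell. The same quantity is then at most $\eta^{1-o(1)}$ at a point of a fixed $\eta$-net, of size $d^C\eta^{-n}$. There, all $n$ values are at most $\eta^{1-o(1)}$, and some row of the Jacobian lies within $\eta^{1-o(1)}$ of the span of the others. By Euler's identity, Lemma~\ref{l.ball}, and independence of the equations, this has probability at most $\eta^{n+1-o(1)}$ per point.

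Likewise, the cell boundaries have an $\eta$-net of size $d^C\eta^{1-n}$. At each of its points, $|P|\le\eta^{1-o(1)}$ has probability at most $\eta^{n-o(1)}$. Both union bounds are $\eta^{1-o(1)}$. Passing from $P$ to $F^K$ costs a power of $d$, which proves stability.

Now consider the complex sphere $\{(1,z):|z|=R/\sqrt d\}$ about $e_0$; the other vertices are the same. For dyadic $t\ge\eta$, the part where $\max(\eta,|\im z|)\asymp t$ has an $\eta$-net of size $O(\eta^{1-n}(t/\eta)^n)$. By Lemma~\ref{l.ball}, at each net point the event $|P|\le\eta^{1-o(1)}|x|^d$ has probability at most $(\eta^{2-o(1)}/t)^n$. Summing over $t$, we get $|P|\ge\eta$ on the whole sphere with overwhelming probability.

The coefficient of $\xi_{\ell\gamma}y^\gamma$ in $P_\ell(1,y/\sqrt d)$ is at most $1/\sqrt{\gamma!}$. Truncation at degree $CR^2$ therefore changes this map by less than $\eta/2$ on $|y|\le R$. Neither map vanishes on the boundary, so both have only isolated zeros in the ball. By Rouch\'e's theorem in several variables they have equally many, counted with multiplicity. B\'ezout's theorem bounds this number by $(CR^2)^n$.
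\end{proof}

On the event in this proof, two modifications change $F^K$ by less than $\eta^3$ in $C^1(K)$, and so preserve $N_K$. The first is Taylor truncation at degree $C\log^2d$, by Cauchy's estimates. It gives $N_K\le B:=(C\log^2d)^n$. The second, by \eqref{e.multi}, is deletion of the coefficients with exponents outside
\[
\mathcal W_K=\Big\{\alpha:\ \big|\sqrt{\alpha_i}-\sqrt d\,|x_{K,i}|/|x_K|\big|\le\log^2d\ \text{ for all }i\Big\}.
\]

Let $Y_K$ be the number of nondegenerate roots in the interior of $K$ after this deletion, capped at $B$. Put $Y=\sum_KY_K$. With overwhelming probability, $Y_K=N_K$ for all kept cells. Their interiors avoid $x_0=0$. Since $N_{n,d}\le d^n$ always, Lemma~\ref{l.stable} gives
\begin{equation}\label{e.NY}
\E[(N_{n,d}-Y)^2]\le\log^Cd.
\end{equation}
Join two cells if their sets $\mathcal W_K$ meet. This is a dependency graph for $(Y_K)$, of degree $D\le\log^Cd$.

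\subsection{Comparison of covariances}
A tilde denotes the corresponding object for Gaussian coefficients.

\begin{lemma}\label{l.covcomp}
If $K$ and $K'$ have distance at least $d^{-1/4}$ from the vertices, then
\[
\Cov(Y_K,Y_{K'})=\Cov(\widetilde Y_K,\widetilde Y_{K'})+O(d^{-c}).
\]
\end{lemma}
\begin{proof}
Let $X$ be the vector of Taylor coefficients of $F^K$ and $F^{K'}$ up to degree $C\log^2d$. Its dimension is at most $\log^Cd$, and $X=\sum\xi_{\ell\alpha}v_{\ell\alpha}$ for deterministic vectors $v_{\ell\alpha}$.

Near these cells, the multinomial law has a binomial marginal of variance $\gg\sqrt d$, so its atoms are $O(d^{-1/4})$. Parseval's identity on the unit torus gives $\sum|v_{\ell\alpha}|^2\ll1$ and $\max|v_{\ell\alpha}|\ll d^{-1/8}$. Let $A^s$ be the $s$-neighborhood of a Borel set $A$, with $0<s<1$. Lindeberg replacement applied to a mollified indicator gives
\[
\PP(X\in A)\le\PP(\widetilde X\in A^s)+s^{-3}d^{-\varepsilon/8}\log^Cd.
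\]
Take $s=d^{-\varepsilon/40}$. By Strassen's theorem, the two arrays can be coupled so that $|X-\widetilde X|\le2s$ with probability $1-O(s)$. Including the Taylor remainders, the two pairs of maps are then $O(s)$-close in $C^1$ on the cells, with probability $1-O(s)$.

For the Gaussian maps, the value and derivative at a real point of the cell have a uniformly bounded joint density. Their $C^2$ norms are at most $\log d$ with overwhelming probability. The first two net arguments of Lemma~\ref{l.stable}, at scale $\sqrt s$, show that both Gaussian cells are $\sqrt s$-stable with probability $1-O(\sqrt s\log^Cd)$.

Hence $(Y_K,Y_{K'})=(\widetilde Y_K,\widetilde Y_{K'})$ with probability $1-O(s^{1/3})$. All four variables are at most $B$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.var}]
Only equal or adjacent cells contribute to $\Var[Y]$ and $\Var[\widetilde Y]$. There are $O(d^{n/4})$ cells within $d^{-1/4}$ of a vertex. Lemma~\ref{l.covcomp} therefore gives
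\[
|\Var[Y]-\Var[\widetilde Y]|\ll Dd^{n/2-c}+DB^2d^{n/4}.
\]
Both variances are $O(DB^2d^{n/2})$. Applying \eqref{e.NY} to both arrays proves the variance comparison, after decreasing $c$. The asymptotic formula follows from \eqref{e.AADL}.

A theorem of Baldi and Rinott \cite{BR} states that a standardized sum $Y$ of $m$ variables bounded by $B$, with a dependency graph of degree $D$, is asymptotically normal if $mD^2B^3/\Var[Y]^{3/2}\to0$. Here this ratio is $O(d^{-n/4}\log^Cd)$. The CLT for $N_{n,d}$ now follows from \eqref{e.NY}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} A. Aguirre and H. H. Nguyen, \emph{Central limit theorem for real zeros of random Weyl polynomials with general coefficients}, arXiv:2609.06754.
\bibitem{ANW} A. Aguirre, H. H. Nguyen, and J. Wang, \emph{Real roots of random Weyl polynomials with general coefficients: expectation and variance}, arXiv:2511.07735.
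\bibitem{AADL} D. Armentano, J.-M. Aza\"is, F. Dalmao, and J. R. Le\'on, \emph{Asymptotic variance of the number of real roots of random polynomial systems}, Proc. Amer. Math. Soc. 146 (2018).
\bibitem{AADL1} D. Armentano, J.-M. Aza\"is, F. Dalmao, and J. R. Le\'on, \emph{Central limit theorem for the number of real roots of Kostlan Shub Smale random polynomial systems}, Amer. J. Math. 143 (2021).
\bibitem{BR} P. Baldi and Y. Rinott, \emph{On normal approximations of distributions in terms of dependency graphs}, Ann. Probab. 17 (1989).
\bibitem{BCP} V. Bally, L. Caramellino, and G. Poly, \emph{Non universality for the variance of the number of real roots of random trigonometric polynomials}, Probab. Theory Related Fields 174 (2019).
\bibitem{DNN} Y. Do, H. H. Nguyen, and O. Nguyen, \emph{Random trigonometric polynomials: universality and non-universality of the variance for the number of real roots}, Ann. Inst. Henri Poincar\'e Probab. Stat. 58 (2022).
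\bibitem{DN} Y. Q. Do and N. D. V. Nguyen, \emph{Real roots of random polynomials: asymptotics of the variance}, arXiv:2303.05478.
\bibitem{DNV} Y. Do, O. Nguyen, and V. Vu, \emph{Roots of random polynomials with coefficients of polynomial growth}, Ann. Probab. 46 (2018).
\bibitem{EO} P. Erd\H os and A. C. Offord, \emph{On the number of real roots of a random algebraic equation}, Proc. London Math. Soc. 6 (1956).
\bibitem{K} M. Kac, \emph{On the average number of real roots of a random algebraic equation}, Bull. Amer. Math. Soc. 49 (1943).
\bibitem{Ko} E. Kostlan, \emph{On the distribution of roots of random polynomials}, in From Topology to Computation, Springer, 1993.
\bibitem{M} N. B. Maslova, \emph{On the variance of the number of real roots of random polynomials}, and \emph{On the distribution of the number of real roots of random polynomials}, Theory Probab. Appl. 19 (1974).
\bibitem{NS} F. Nazarov and M. Sodin, \emph{On the number of nodal domains of random spherical harmonics}, Amer. J. Math. 131 (2009).
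\bibitem{HN} H. H. Nguyen, \emph{On a condition number of general random polynomial systems}, Math. Comp. 85 (2016).
\bibitem{N26} N. D. V. Nguyen, \emph{Logarithmic variance of the number of real zeros of generalized Kac polynomials}, arXiv:2611.39912.
\bibitem{NV} O. Nguyen and V. Vu, \emph{Random polynomials: central limit theorems for the real roots}, Duke Math. J. 170 (2021).
\bibitem{RV} M. Rudelson and R. Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. 218 (2008).
\bibitem{RV13} M. Rudelson and R. Vershynin, \emph{Hanson--Wright inequality and sub-gaussian concentration}, Electron. Commun. Probab. 18 (2013).
\bibitem{RV15} M. Rudelson and R. Vershynin, \emph{Small ball probabilities for linear images of high-dimensional distributions}, Int. Math. Res. Not. (2015).
\bibitem{SS} M. Shub and S. Smale, \emph{Complexity of Bezout's theorem II: volumes and probabilities}, in Computational Algebraic Geometry, Birkh\"auser, 1993.
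\bibitem{Su} E. Subag, \emph{Concentration for the zero set of large random polynomial systems}, arXiv:2303.11924.
\bibitem{TV} T. Tao and V. Vu, \emph{Local universality of zeroes of random polynomials}, Int. Math. Res. Not. (2015).
\bibitem{W} M. Wschebor, \emph{On the Kostlan--Shub--Smale model for random polynomial systems. Variance of the number of roots}, J. Complexity 21 (2005).
\bibitem{Y} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983).
\end{thebibliography}
\end{document}
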